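\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Hit}{\mathcal H_d(S)}
\newcommand{\Mod}{\mathrm{Mod}(S)}
\newcommand{\tl}{\mathrm{tl}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Simple root pressure metrics]{The large scale geometry of simple root pressure metrics on Hitchin components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Teichm\"uller space, with the Weil--Petersson metric, is quasi-isometrically embedded in the $\mathsf{PSL}(d,\mathbb R)$ Hitchin component of a closed surface, with the simple root pressure metric, for every $d\ge3$. The translation length of a pseudo-Anosov mapping class is comparable to the volume of its mapping torus. We also show that there are Hitchin representations arbitrarily far from the Fuchsian locus, which settles the simple root version of a conjecture of Canary.
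\end{abstract}
\maketitle

\section{Introduction}

In this paper, we prove lower bounds for distances in the simple root pressure metric on a Hitchin component. They show that this metric retains the large scale features of the Weil--Petersson metric in every rank.

Bray, Canary, Kao and Martone \cite{BCKM,BCKM2} developed the thermodynamics of cusped Hitchin representations as a step towards a geometry of Hitchin components parallel to Weil--Petersson geometry. Any such theory must rule out short cuts through the non-Fuchsian representations. This is a real issue. Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM} found that, for pressure metrics defined by Finsler lengths, certain unbounded subsets of Teichm\"uller space become bounded in the Hitchin component. We show that nothing of the kind happens for simple roots.

\medskip\noindent
{\bf Main results:} Throughout, $S$ is a closed oriented surface of genus $g\ge2$, $\Gamma=\pi_1(S)$, $d\ge 3$, and $\Hit$ is the Hitchin component for $\mathsf{PSL}(d,\mathbb R)$. We identify Teichm\"uller space $\mathcal T(S)$ with the Fuchsian locus in $\Hit$. If $\lambda_1>\cdots>\lambda_d$ are the moduli of the eigenvalues of $\rho(\gamma)$, let
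$$\alpha_k(\rho(\gamma))=\log\frac{\lambda_k}{\lambda_{k+1}}\qquad\text{and}\qquad\omega_k(\rho(\gamma))=\log(\lambda_1\cdots\lambda_k).$$
Fix $k\in\{1,\dots,d-1\}$, and let $R_T(\rho)$ be the set of non-trivial conjugacy classes with $\alpha_k(\rho(\gamma))\le T$. The pressure intersection and the pressure form of $\alpha_k$ are
$$\mathbf I^k(\rho,\eta)=\lim_{T\to\infty}\frac1{\#R_T(\rho)}\sum_{[\gamma]\in R_T(\rho)}\frac{\alpha_k(\eta(\gamma))}{\alpha_k(\rho(\gamma))}\qquad\text{and}\qquad\mathbf P^k_\rho=\mathrm{Hess}_\rho\,\mathbf I^k(\rho,\cdot).$$
The form $\mathbf P^1$ is the {\em simple root} (or {\em Liouville}) {\em pressure metric} of Bridgeman, Canary, Labourie and Sambarino \cite{BCLS2}. It is an analytic Riemannian metric. Every $\mathbf P^k$ is non-negative and invariant under the mapping class group $\Mod$, and restricts to a multiple of the Weil--Petersson metric on $\mathcal T(S)$. Let $d_k$ be the path pseudo-metric of $\mathbf P^k$ on $\Hit$.

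\begin{thmx}[Undistortion]\label{A}
There is $C=C(d,g)>0$ so that, for all $X,Y\in\mathcal T(S)$,
$$\frac1C\,d_{WP}(X,Y)-C\le d_k(X,Y)\le C\,d_{WP}(X,Y).$$
\end{thmx}

Together with the work of Brock \cite{Br1} and Brock--Farb \cite{BF}, this gives the following.

\begin{cor}
The pants graph of $S$ embeds quasi-isometrically in $(\Hit,d_k)$. In particular, $(\Hit,d_k)$ has infinite diameter and contains quasi-flats of dimension $\lfloor\frac{3g-2}2\rfloor$.
\end{cor}

Let $\tl_k(\phi)=\lim\frac1nd_k(\rho,\phi^n\rho)$ be the stable translation length of $\phi\in\Mod$. The next result extends Brock's theorem \cite{Br2} to Hitchin components.

\begin{thmx}[Translation lengths]\label{B}
There is $C=C(d,g)>0$ so that, if $\phi\in\Mod$ is pseudo-Anosov with hyperbolic mapping torus $N_\phi$, then
$$\frac1C\,\mathrm{vol}(N_\phi)\le\tl_k(\phi)\le C\,\mathrm{vol}(N_\phi).$$
\end{thmx}

Canary \cite{Can} conjectured that the distance to the Fuchsian locus is unbounded for the spectral radius pressure metric, and posed the same problem for $\mathbf P^1$. We solve the second problem.

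\begin{thmx}[Distance to the Fuchsian locus]\label{C}
The function $\rho\mapsto d_k(\rho,\mathcal T(S))$ is unbounded on $\Hit$. In particular, $\Hit/\Mod$ has infinite diameter.
\end{thmx}

By contrast, the moduli space of Riemann surfaces has finite Weil--Petersson diameter \cite{Masur}.

\medskip\noindent
{\bf The main estimate:} The three theorems rest on one uniform estimate. A Hitchin representation $\rho$ has a geodesic current $\mu_k^\rho$, which assigns to a box of geodesics the logarithm of a cross ratio. We call a box {\em sparse} if its $\Gamma$-translates overlap in a controlled way. This is a purely combinatorial condition, defined in Section \ref{prep}.

\begin{thmx}[Barriers]\label{D}
There are $0<\eps_1<\eps_2$ and $\delta>0$, depending only on $d$ and $g$, with the following property. If $B$ is a sparse box, $\mu_k^\rho(B)\le\eps_1$ and $\mu_k^\eta(B)\ge\eps_2$, then $d_k(\rho,\eta)\ge\delta$.
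\end{thmx}

The pressure form controls the variation of the conditional measures of $\mu_k$. So a short path nearly preserves the shape of $\mu_k$ on a suitable sub-box. A priori the mass could still change by an overall factor. We exclude this by using that the cross ratio comes from a kernel of finite rank.

\medskip\noindent
{\bf Historical remarks:} Pressure metrics on Hitchin components were introduced in \cite{BCLS,BCLS2}, following Thurston, Wolpert \cite{Wol}, Bonahon \cite{Bon} and McMullen \cite{McM}. Labourie--Wentworth \cite{LW} and Dai \cite{Dai} studied them at the Fuchsian locus, and Sambarino \cite{Sam2} determined where they degenerate. Open problems about their geometry are collected in \cite{BCS,Can}. The closest earlier work on the global geometry is \cite{BHMM}, whose distance estimates are upper bounds. We do not identify the metric completion, and we do not treat the spectral radius metric or surfaces with cusps.

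Several ingredients are adapted from elsewhere. Lemma \ref{density} is the classical determinantal solution of the two-dimensional Toda system. Lemma \ref{collar} is a variant of the collar inequalities of Lee--Zhang \cite{LZ} and Beyrer--Pozzetti \cite{BP}. Proposition \ref{local} is in the spirit of McMullen's boundary formula for the Weil--Petersson metric \cite{McM}. The symmetry used in Proposition \ref{volume} is that of Arnold's helicity \cite{Arn} and of the Godbillon--Vey invariant. Section \ref{translation} uses Rauzy--Veech induction, with Zorich's grouping of the moves \cite{Zor}.

\medskip\noindent
{\bf Outline of paper:} Section 2 contains background. In Section 3 we give a local formula for the pressure form. Section 4 uses it to control conditional measures, and Section 5 proves Theorem \ref{D}. In Section 6 we build chains of sparse boxes from pseudo-Anosov foliations. Section 7 contains the proofs of Theorems \ref{B} and \ref{A}, and Section 8 contains the proof of Theorem \ref{C}.

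\section{Background on Hitchin representations and their currents}

We regard a pair $(x,y)$ of distinct points of the oriented circle $\partial\Gamma$ as the geodesic from $y$ to $x$. Intervals in $\partial\Gamma$ are ordered counterclockwise. A {\em box} is a set $B=I\times J$, where $I$ and $J$ are disjoint non-degenerate closed intervals. Its {\em gaps} are the closures of the two components of $\partial\Gamma\setminus(I\cup J)$. Unless we say otherwise, $C$ and $c$ denote positive constants depending only on $d$ and $g$.

\begin{thm}\label{facts}
Let $\rho\in\Hit$ and $1\le j\le d-1$.
\begin{enumerate}
\item {\rm(\cite{Lab}, \cite[Thm. 6.1]{BCLS})} There is a H\"older equivariant map $\xi=(\xi^1,\dots,\xi^{d-1})$ from $\partial\Gamma$ to the variety of full flags. It takes distinct points to transverse flags, and takes $\gamma^+$ to the attracting flag of $\rho(\gamma)$. It varies analytically with $\rho$ in the uniform topology.
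\item {\rm(\cite{Lab,PS,PSW})} The image of $\xi^j$ is a $C^1$ curve in the Grassmannian, with tangent line $\mathrm{Hom}(\xi^j/\xi^{j-1},\xi^{j+1}/\xi^j)$. The topological entropy of $\alpha_j$ is $1$.
\item {\rm(\cite{Lab2,MZ})} Let $E_j(x)$ be a unit vector spanning $\Lambda^j\xi^j(x)$, and let $K_j(x,y)=|E_j(x)\wedge E_{d-j}(y)|$. There is a geodesic current $\mu_j=\mu_j^\rho$ with
$$\mu_j([x,x']\times[y,y'])=\log\frac{K_j(x,y)K_j(x',y')}{K_j(x,y')K_j(x',y)}$$
for every box. The intersection number of $\mu_j+\mu_{d-j}$ with a closed curve $\gamma$ is a fixed multiple of $\omega_j(\rho(\gamma))+\omega_j(\rho(\gamma^{-1}))$.
\item {\rm(\cite{BCLS,BCLS2})} The function $\mathbf I^j$ is analytic on $\Hit\times\Hit$, and attains its minimum value $1$ along the diagonal.
\end{enumerate}
\end{thm}

Notice that $\mu_{d-j}(J\times I)=\mu_j(I\times J)$. Also $\mathbf P^{d-j}=\mathbf P^j$, since $\alpha_{d-j}(\rho(\gamma))=\alpha_j(\rho(\gamma^{-1}))$. Let $\nu_j$ be the measure on $\partial\Gamma$ given by arc length on the curve $\xi^j$, and set $K_0=K_d=1$.

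\begin{lem}\label{density}
We have $\mu_j=f_j\cdot\nu_j\otimes\nu_{d-j}$, where $f_j=K_{j-1}K_{j+1}/K_j^2$.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_d$ be an orthonormal basis adapted to $\xi(x)$. Let $n_1,\dots,n_d$ be an orthonormal basis adapted to $\xi(y)$, listed in reverse order. Then $K_j$ is the absolute value of the leading $j\times j$ minor of $(\langle e_a,n_b\rangle)$. By Theorem \ref{facts}(2), up to sign, differentiating this minor with respect to arc length in $x$ replaces row $j$ by row $j+1$. Differentiating in $y$ does the same for columns. The Desnanot--Jacobi identity gives $|\partial_x\partial_y\log K_j|=f_j$. Since $f_j$ is continuous and positive, the sign is constant, and the lemma follows.
\end{proof}

From now on we write $\mu$, $f$ and $K$ for $\mu_k$, $f_k$ and $K_k$. The cross ratios of $K_{k\pm1}$ are at least $1$. Hence, for every box $[x,x']\times[y,y']$,
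\begin{equation}\label{TP}
f(x,y)f(x',y')\ge e^{-2\mu([x,x']\times[y,y'])}f(x,y')f(x',y).
\end{equation}

For $y\in\partial\Gamma$, let $\tau_y=\tau_y^\rho=f(\cdot,y)\nu_k$. This is a measure on $\partial\Gamma\setminus\{y\}$, and
$$\mu(dx,dy)=\tau_y(dx)\,\nu_{d-k}(dy).$$
Up to sign, a primitive of $\tau_y$ is
$$\partial_y\log K(x,y)=\frac{E_k(x)\wedge E'_{d-k}(y)}{E_k(x)\wedge E_{d-k}(y)},$$
where the prime denotes the derivative with respect to arc length. So the ratio of the $\tau_y$-lengths of two intervals is an analytic projective invariant of the flags at $y$ and at the endpoints. In particular, $\gamma_*\tau_y$ is a multiple of $\tau_{\gamma y}$. Evaluating the primitive in an eigenbasis of $\rho(\gamma)$ shows that
\begin{equation}\label{scale}
\tau_y(\gamma A)=e^{-\alpha_k(\rho(\gamma))}\tau_y(A)\qquad\text{if }y=\gamma^-.
\end{equation}
The action of $\Gamma$ on triples is cocompact. So every interval in $\partial\Gamma\setminus\{y\}$ can be prolonged on either side by a definite proportion of its $\tau_y$-length, the proportion depending only on $\rho$. Hence $\tau_y$ has infinite mass at both ends, and gives an affine coordinate $\partial\Gamma\setminus\{y\}\to\mathbb R$.

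The functions $\gamma\mapsto\alpha_j(\eta(\gamma))$ and $\gamma\mapsto\omega_j(\eta(\gamma))$ extend uniquely to continuous linear functionals on oriented geodesic currents \cite{Dre,BCLS2}. We denote these by $\langle\,\cdot\,,\alpha_j(\eta)\rangle$ and $\langle\,\cdot\,,\omega_j(\eta)\rangle$, and set $V_j(\rho)=\langle\mu_j^\rho,\alpha_j(\rho)\rangle$. Then
\begin{equation}\label{pairing}
\langle\mu_j^\rho,\alpha_j(\eta)\rangle=V_j(\rho)\,\mathbf I^j(\rho,\eta).
\end{equation}
For $j=1$ this is in \cite{BCLS2}. In general, Theorem \ref{facts}(2) shows that $\nu_j$ is a conformal measure of exponent $1$ for the $\alpha_j$-component of the Iwasawa cocycle, and that $1$ is the entropy of this cocycle. The same holds for $\nu_{d-j}$ and the dual cocycle. By \cite{Led,Sam}, the invariant current in the class of $\nu_j\otimes\nu_{d-j}$ induces the measure of maximal entropy of the $\alpha_j$-flow. Equidistribution of closed orbits then gives (\ref{pairing}).

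\begin{lem}\label{collar}
If $a,b,y',y$ are distinct and cyclically ordered, in either direction, then
$$\mu([a,b]\times[y',y])\ge\frac12\log\frac{\tau_y([a,y'])}{\tau_y([b,y'])}.$$
Here intervals are taken in the given direction.
\end{lem}

\begin{proof}
Inequality (\ref{TP}) is unchanged by reversing the orientation, so assume that the order is counterclockwise. Fix $x\in[a,b]$. For $(u,w)\in(x,y')\times(y',y)$, let $\Phi(u,w)=\mu([x,u]\times[w,y])$. By (\ref{TP}), $f(x,w)f(u,y)\ge e^{-2\Phi(u,w)}f(x,y)f(u,w)$. Integrating in $u$ and $w$ gives
$$\tau_y([x,y'])\int_{y'}^yf(x,w)\,\nu_{d-k}(dw)\ge f(x,y)\iint e^{-2\Phi}\,d\mu.$$
The function $\Phi$ is continuous, and is unbounded because $K$ vanishes on the diagonal. So for every $s>0$ the set $\{\Phi\le s\}$ contains a box of mass $s$. Therefore $\iint e^{-2\Phi}d\mu\ge\int_0^\infty2se^{-2s}ds=\frac12$. Divide by $\tau_y([x,y'])$ and integrate over $x\in[a,b]$ with respect to $\nu_k$.
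\end{proof}

\section{A local formula for the pressure form}

Fix $\rho$. Let $\widetilde U$ be the space of pairs $u=(y,[a,b])$, where $[a,b]$ is a non-degenerate compact interval in $\partial\Gamma\setminus\{y\}$. We give $u$ the coordinates $(x,y,r)$, where $x$ is the $\tau_y$-midpoint of $[a,b]$ and $r$ is its $\tau_y$-length. The measure
$$dm=\mu(dx,dy)\,\frac{dr}r=\nu_{d-k}(dy)\,\tau_y(dx)\,\frac{dr}r$$
descends to the compact space $U=\widetilde U/\Gamma$.

Let $g_s$ shrink the interval about its midpoint by the factor $e^{-s}$. Let $h_\theta$ translate the interval by $\theta$ times its length. Both flows commute with $\Gamma$ and preserve $m$.

For $\eta\in\Hit$, define a function on $U$ by
$$p_\eta(u)=\frac{\tau^\eta_y([a,x])}{\tau^\eta_y([a,b])},$$
where $x$ is still the midpoint for $\rho$. Thus $p_\rho=\frac12$. A dot will denote the derivative at $\rho$ along a tangent vector $v$, with all points of $\partial\Gamma$ held fixed. We write $\|v\|=\mathbf P^k(v,v)^{1/2}$.

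\begin{prop}\label{local}
For every $v\in T_\rho\Hit$,
$$V_k(\rho)\,\|v\|^2=\frac4{\log2}\int_U\dot p^{\,2}\,dm.$$
\end{prop}

\begin{proof}
Let $L(u)=-\log\tau_y^\eta([a,b])$. The functions $L\circ g_s-L$ and $b_\theta=L\circ h_\theta-L$ are continuous and descend to $U$. By (\ref{scale}), the cocycle $L\circ g_s-L$ has period $\alpha_k(\eta(\gamma))$ on the closed orbit of $g_s$ associated to $\gamma$. Weighted closed curves are dense among currents, so
$$\int_U(L\circ g_s-L)\,dm=s\,\langle\mu^\rho,\alpha_k(\eta)\rangle.$$
Moreover $b_{-\theta}=-b_\theta\circ h_{-\theta}$, so $\int(b_\theta+b_{-\theta})\,dm=0$.

The two halves of $u$ are $g_{\log2}h_{\pm1/4}(u)$. Hence
$$-\log\big(p_\eta(1-p_\eta)\big)=\sum_{\theta=\pm1/4}\big((L\circ g_{\log2}-L)\circ h_\theta+b_\theta\big).$$
Integrating, and using (\ref{pairing}), we get
$$2\log 2\cdot V_k(\rho)\,\mathbf I^k(\rho,\eta)=-\int_U\log\Big(\tfrac14-\big(p_\eta-\tfrac12\big)^2\Big)\,dm.$$
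The function $p_\eta$ depends analytically on $\eta$, uniformly on $U$. Differentiate twice at $\eta=\rho$.
\end{proof}

To use this formula we need an upper bound for $V_k$.

\begin{prop}\label{volume}
The function $V=\sum_jV_j$ is constant on $\Hit$. Consequently $\int_U\dot p^{\,2}\,dm\le C\|v\|^2$ for every $\rho$ and $v$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{sym}
\langle\mu_i^\rho,\omega_j(\eta)\rangle=\langle\mu_j^\eta,\omega_i(\rho)\rangle.
\end{equation}
Give $\partial\Gamma$ the length metric defined by the measure $\sum_l(\nu_l^\rho+\nu_l^\eta)$. All the limit curves of $\rho$ and $\eta$ are then Lipschitz, and $\Gamma$ acts by bi-Lipschitz maps. So the quotient $\Theta$ of the space of positively ordered triples $(y,z,x)$ is a closed oriented Lipschitz $3$-manifold.

Let $c_i(\gamma,x)=\log\|\Lambda^i\rho(\gamma)E_i(x)\|$. A Lipschitz partition of unity gives a locally Lipschitz function $h$ on triples with $h\circ\gamma=h+c_i(\gamma,x)$. Since
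$$\log K_i(\gamma x,\gamma y)=\log K_i(x,y)-c_i(\gamma,x)-c_{d-i}(\gamma,y),$$
the form $\lambda=dh+\partial_x\log K_i\,dx$ descends to $\Theta$. Its integral over the closed $z$-line associated to $\gamma$ is $\omega_i(\rho(\gamma))$. By Lemma \ref{density}, $d\lambda$ is the bounded $2$-form $\pm\mu_i^\rho$, with a universal sign.

Define $\lambda'$ in the same way from $j$ and $\eta$. Up to a common sign, the two sides of (\ref{sym}) are $\int_\Theta\lambda'\wedge d\lambda$ and $\int_\Theta\lambda\wedge d\lambda'$. These are equal by Stokes' theorem for $\lambda\wedge\lambda'$, which holds for bounded forms with bounded differential \cite{Whi}.

We have $\alpha_i=2\omega_i-\omega_{i-1}-\omega_{i+1}$, where $\omega_0=\omega_d=0$, and the matrix of this relation is symmetric. So (\ref{sym}) shows that $Q(\rho,\eta)=\sum_j\langle\mu_j^\rho,\alpha_j(\eta)\rangle$ is symmetric. For fixed $\eta_0$,
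$$V(\rho)\le Q(\rho,\eta_0)=Q(\eta_0,\rho)=\sum_jV_j(\eta_0)\,\mathbf I^j(\eta_0,\rho),$$
so $V$ is locally bounded. By (\ref{pairing}) and Theorem \ref{facts}(4), in a local chart both $Q(\rho,\eta)-V(\rho)$ and $Q(\eta,\rho)-V(\eta)$ are $O(|\rho-\eta|^2)$. Thus $V(\rho)-V(\eta)=O(|\rho-\eta|^2)$, and $V$ is constant. The last claim follows from Proposition \ref{local}, since each $V_j$ is positive.
\end{proof}

\section{Preparing to bound the length of a path}\label{prep}

A box $B=I\times J$ is {\em sparse} if the following holds. Whenever $\gamma_1,\dots,\gamma_4\in\Gamma$ are distinct and the boxes $\gamma_iB$ have a common point, there are $i\ne j$ so that $\gamma_iI$ contains a gap of $\gamma_jB$ and $\gamma_jJ$ contains a gap of $\gamma_iB$. If $I\times J$ is sparse, then so is $J\times I$.

Let $x_0$ be the first point of $I$. For $y\in J$ and $q\in I$, set
$$F_y(q)=\frac{\tau_y([x_0,q])}{\tau_y(I)}\qquad\text{and}\qquad e(y)=\sup_{q\in I}|\dot F_y(q)|.$$

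\begin{prop}\label{fisher}
If $B=I\times J$ is sparse and $e^{2\mu(B)}\le\frac32$, then
$$\int_Je(y)^2\,\mu(I\times dy)\le C\|v\|^2.$$
\end{prop}

\begin{proof}
We use the embedding $H^{3/4}(0,1)\subset C[0,1]$, with the Sobolev seminorm written in terms of second differences (see \cite{DL}). If $W$ is continuous on $[0,1]$ and vanishes at the endpoints, it gives
$$\sup|W|^2\le C\iint\big|W(t+\tfrac\ell2)-2W(t)+W(t-\tfrac\ell2)\big|^2\,\ell^{-5/2}\,dt\,d\ell.$$
The integral is over all subintervals of $[0,1]$, with midpoint $t$ and length $\ell$.

Fix $y\in J$ and apply this to $W=\dot F_y\circ F_y^{-1}$. If $[a,b]\subset I$ corresponds under $F_y$ to the interval with midpoint $t$ and length $\ell$, then the second difference is $-2\ell\,\dot p(y,[a,b])$. Moreover $\ell=r/\tau_y(I)$, $dt=\tau_y(dx)/\tau_y(I)$ and $\mu(I\times dy)=\tau_y(I)\,\nu_{d-k}(dy)$. Integrating in $y$, we obtain
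$$\int_Je(y)^2\mu(I\times dy)\le C\int_{\{y\in J,\ [a,b]\subset I\}}\dot p^{\,2}\Big(\frac r{\tau_y(I)}\Big)^{1/2}dm=C\int_U\dot p^{\,2}\sum_\gamma\Big(\frac r{\tau_y(\gamma I)}\Big)^{1/2}dm.$$
The sum is over those $\gamma$ with $y\in\gamma J$ and $[a,b]\subset\gamma I$. All the corresponding boxes $\gamma B$ contain $(x,y)$, and $\tau_y(\gamma I)\ge r$.

If $\Omega$ is a gap of such a box $\gamma B$, Lemma \ref{collar} gives $\tau_y(\Omega)\ge2\tau_y(\gamma I)$. Since $B$ is sparse, at most three of the $\gamma$ can have $\tau_y(\gamma I)$ in any given range $[2^nr,2^{n+1}r)$. So the sum is at most $3\sum_{n\ge0}2^{-n/2}$. Now apply Proposition \ref{volume}.
\end{proof}

Applying Proposition \ref{fisher} to $\mu_{d-k}$ and $J\times I$ gives the same estimate with the roles of $x$ and $y$ exchanged.

\section{Barriers}

In this section we prove Theorem \ref{D}. Let $D=\binom dk$. For a $D\times D$ matrix $\pi$ and $s\in\mathbb R$, let
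$$\Delta(\pi,s)=\det\Big(\exp\Big(s\sum_{a'\le a,\ b'\le b}\pi_{a'b'}\Big)\Big)_{0\le a,b\le D}.$$
Suppose that a box of mass $\beta$ is divided into $D\times D$ cells by points $x_0<\dots<x_D$ and $y_0<\dots<y_D$, and that the cells have masses $\beta\pi_{ab}$. On a box, $K$ is the pairing of two curves in dual spaces of dimension $D$. So $\det(K(x_a,y_b))=0$. Rescaling rows and columns gives
\begin{equation}\label{rank}
\Delta(\pi,\beta)=0.
\end{equation}
We use this identity twice. The first use is to find a grid on which the mass is well spread.

\begin{lem}\label{grid}
There is $c_1\in(0,1)$, depending only on $D$, with the following property. If $\eps=\mu(I\times J)$ is small enough in terms of $D$, then $I$ and $J$ can be divided into consecutive intervals $I_0,\dots,I_{D+1}$ and $J_0,\dots,J_{D+1}$ so that $\mu(I_a\times J_b)\ge c_1\eps$ for all $a,b$.
\end{lem}

\begin{proof}
First divide $I\times J$ into $D\times D$ cells so that every row and column has mass $\eps/D$. Taking differences of consecutive rows and columns in (\ref{rank}) gives $\det(\eps\pi+O(\eps^2))=0$. Hence $\det\pi=O(\eps)$, so $\pi$ is a definite distance from the identity matrix divided by $D$. Thus a definite proportion of the mass lies off the diagonal.

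Cutting $I$ and $J$ after the same number of intervals, we find $I=I^-\cup I^+$ and $J=J^-\cup J^+$ with
$$\mu(I^-\times J^+)=\mu(I^+\times J^-)\ge c_0\eps,$$
where $c_0>0$ depends only on $D$. Divide $I^-$ into $D+2$ intervals $I_a$ with equal values of $\mu(I_a\times J^+)$. Divide $J^-$ into $D+2$ intervals $J_b$ with equal values of $\mu(I^+\times J_b)$. Integrating (\ref{TP}) gives
$$\eps\,\mu(I_a\times J_b)\ge\mu(I_a\times J_b)\,\mu(I^+\times J^+)\ge e^{-2\eps}\Big(\frac{c_0\eps}{D+2}\Big)^2.$$
Finally, add $I^+$ to $I_{D+1}$ and $J^+$ to $J_{D+1}$.
\end{proof}

Set $c_2=c_1/20$. Fix $\eps>0$ so small that Lemma \ref{grid} applies, $e^{2\eps}\le\frac32$ and $\eps\le c_2/2$.

Given a subdivision as in Lemma \ref{grid}, let $I_*=I_1\cup\dots\cup I_D$, $J_*=J_1\cup\dots\cup J_D$ and $\beta=\mu(I_*\times J_*)$. A {\em cross cell} is a cell $I_a\times J_b$ other than the four corner cells.

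\begin{lem}\label{shape}
Suppose that $B=I\times J$ is sparse, that $\mu(B)\le\eps$, and that every cross cell has mass at least $c_1\eps/4$. Then, for every cross cell $Z$, the derivative of $\mu(Z)/\beta$ along $v$ has absolute value at most $C\|v\|$.
\end{lem}

\begin{proof}
By (\ref{TP}), if $A$ precedes $A'$ in $I$ and $y<y'$ in $J$, then
\begin{equation}\label{mono}
\frac{\tau_{y'}(A')}{\tau_{y'}(A)}\ge e^{-2\mu(I\times[y,y'])}\,\frac{\tau_y(A')}{\tau_y(A)}.
\end{equation}
Let $y\in J_*$ and $1\le a\le D$. Compare $y$ with the points of $J_0$ in (\ref{mono}), and integrate. The part of $I$ preceding $I_a$ is seen to have $\tau_y$-length at most
$$e^{2\eps}\,\frac{\mu(B)}{\mu(I_a\times J_0)}\,\tau_y(I_a)\le\frac8{c_1}\tau_y(I_a).$$
Comparison with $J_{D+1}$ gives the same bound for the part following $I_a$. Therefore
\begin{equation}\label{doeblin}
\tau_y(I_a)\ge c_2\,\tau_y(I)\qquad\text{for }y\in J_*\text{ and }1\le a\le D.
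\end{equation}

Write $I_*=[x_*,x^*]$ and $J_*=[y_*,y^*]$. For $y\in J_*$ and $q\in I$, let
$$G_y(q)=\frac{F_y(q)-F_y(x_*)}{F_y(x^*)-F_y(x_*)}.$$
By (\ref{doeblin}), $|G_y(q)|\le C$ and $|\dot G_y(q)|\le Ce(y)$.

We next bound the total variation of $y\mapsto G_y(q)$ on $J_*$. Suppose that $q\in I_*$. By (\ref{mono}), $\log\frac{G_y(q)}{1-G_y(q)}$ increases by at most $2\mu(I\times[y,y'])$ on $[y,y']$. So the positive variation of $G_y(q)$ is at most $\eps/2$. By (\ref{doeblin}), either $G_y(q)\le1-c_2$ for all $y$ (if $q\in I_1$), or $G_y(q)\ge c_2$ for all $y$ (if $q\notin I_1$). Hence the total variation is at most
$$1-c_2+\eps\le1-c_2/2.$$
If instead $q$ is an endpoint of $I$, then (\ref{mono}) and (\ref{doeblin}) bound the total variation by $C$.

Now define the marginal distribution functions
$$\Phi(q)=\frac{\mu([x_*,q]\times J_*)}\beta\quad(q\in I_*),\qquad\Psi(y)=\frac{\mu(I_*\times[y_*,y])}\beta\quad(y\in J_*).$$
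Then $\Phi(q)=\int_{J_*}G_y(q)\,d\Psi(y)$. Along a path through $\rho$, integration by parts gives
$$\Phi^t(q)-\Phi(q)=\int_{J_*}(G^t_y(q)-G_y(q))\,d\Psi^t(y)-\int_{J_*}(\Psi^t(y)-\Psi(y))\,d_yG_y(q).$$
There are no boundary terms, since $\Psi^t$ is $0$ at $y_*$ and $1$ at $y^*$. By Theorem \ref{facts}(1), the difference quotients converge uniformly and $d\Psi^t$ converges weakly. So
$$\dot\Phi(q)=\int_{J_*}\dot G_y(q)\,d\Psi(y)-\int_{J_*}\dot\Psi(y)\,d_yG_y(q).$$
Since $d\Psi\le\mu(I\times dy)/\beta$ and $\beta\ge c_1\eps/4$, Proposition \ref{fisher} and the Cauchy--Schwarz inequality give $\int e\,d\Psi\le C\|v\|$. Therefore
$$\sup|\dot\Phi|\le C\|v\|+(1-c_2/2)\sup|\dot\Psi|.$$
Exchanging $x$ and $y$ gives the same inequality with $\Phi$ and $\Psi$ exchanged. Both suprema are finite, so both are at most $C\|v\|$.

Finally, suppose that $Z=[q,q']\times J_b$ is a cell with $1\le b\le D$. Then
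$$\frac{\mu(Z)}\beta=\int_{J_b}(G_y(q')-G_y(q))\,d\Psi(y).$$
The same differentiation, now with boundary terms, bounds the derivative by $C(\int e\,d\Psi+\sup|\dot\Psi|)\le C\|v\|$. The remaining cross cells are symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\mathcal Z$ be the compact set of $D\times D$ matrices whose entries are at least $c_1$ and sum to $1$. Let $\pi\in\mathcal Z$, and expand $\Delta(\pi,s)$ as a sum over permutations. Removing an inversion from a permutation strictly increases the exponent of its term. So the identity permutation dominates as $s\to\infty$, and the analytic function $\Delta(\pi,\cdot)$ does not vanish on any interval. By compactness there is $\delta_1\in(0,c_1/4)$ with the following property:
\begin{itemize}
\item[($*$)] For each $\pi\in\mathcal Z$ and $\beta\in[c_1\eps,\eps]$ there is $s\in[\beta/2,\beta]$ so that $\Delta(\pi',s)\ne0$ whenever each entry of $\pi'$ is within $\delta_1$ of the corresponding entry of $\pi$.
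\end{itemize}

Set $\eps_2=\eps$, $\eps_1=c_1\eps/2$ and $\delta=\delta_1/C$, where $C$ is the constant in Lemma \ref{shape}. Suppose that a path $\rho_t$ from $\rho=\rho_0$ to $\eta$ has length less than $\delta$. Write $\mu^t$ for the current of $\rho_t$, and let $T$ be the first time with $\mu^T(B)=\eps$.

Subdivide $B$ by applying Lemma \ref{grid} to $\mu^T$, and keep this subdivision fixed. Let $\beta(t)=\mu^t(I_*\times J_*)$, and let $\pi(t)$ be the matrix of the numbers $\mu^t(I_a\times J_b)/\beta(t)$ for $1\le a,b\le D$. Let $s$ be given by ($*$) for $\pi(T)$ and $\beta(T)$.

Let $[T',T]\subset[0,T]$ be the maximal interval on which every cross cell has mass at least $c_1\eps/4$. By Lemma \ref{shape}, on this interval each ratio $\mu^t(Z)/\beta(t)$ stays within $\delta_1$ of its value at $T$. By ($*$) and (\ref{rank}), $\beta(t)\ne s$ on $[T',T]$. Since $\beta(T)\ge s$, continuity gives
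$$\beta(t)>s\ge\beta(T)/2\qquad\text{for }t\in[T',T].$$
The value of each ratio at $T$ is at least $c_1>4\delta_1$. So on $[T',T]$ every cross cell satisfies
$$\mu^t(Z)\ge\tfrac12\cdot\tfrac34\,\mu^T(Z)\ge\tfrac38c_1\eps>\tfrac14c_1\eps.$$
By maximality, $T'=0$. But then $\mu^\rho(B)\ge\beta(0)>\beta(T)/2\ge\eps_1$, which is a contradiction.
\end{proof}

\section{Chains of boxes}

Fix the flat structure of a pseudo-Anosov map. Let $\mathsf T$ and $\mathsf T'$ be the $\mathbb R$-trees of vertical and horizontal leaves in the universal cover $\widetilde S$. The group $\Gamma$ acts freely on both, and $\widetilde S\to\mathsf T\times\mathsf T'$ is injective. Write $\ell(\gamma)$ for translation length on $\mathsf T$.

We use the following standard fact. If the axes of $\gamma$ and $\gamma'$ in $\mathsf T$ share a segment of length $\ell(\gamma)+\ell(\gamma')$, then $\gamma$ and $\gamma'$ lie in a common cyclic group. Indeed, after inverting one of them if necessary, their commutator fixes a point, and so is trivial.

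Each point of $\mathsf T$ corresponds to a leaf or a complementary polygon of the lifted vertical geodesic lamination. So the endpoints of a non-degenerate segment $\sigma\subset\mathsf T$ determine two leaves; for a polygon we take the side facing $\sigma$. These leaves have four distinct endpoints. The oriented geodesics which run between the two leaves form two boxes $I\times J$ and $J\times I$, whose gaps are the arcs cut off by the leaves. We call them the {\em boxes of $\sigma$}, and set
$$M_\rho(\sigma)=\mu^\rho(I\times J)+\mu^\rho(J\times I).$$
The function $M_\rho$ is positive and $\Gamma$-invariant. If $\sigma$ contains segments $\sigma_1$ and $\sigma_2$ with disjoint interiors, then $M_\rho(\sigma)\ge M_\rho(\sigma_1)+M_\rho(\sigma_2)$.

Call $\sigma$ {\em primitive} if no $\gamma\ne1$ whose axis contains $\sigma$ has $\ell(\gamma)<|\sigma|/2$. Suppose that $\sigma$ is not primitive. By the fact above, the offending elements lie in a cyclic group. We call a generator $\kappa$ of its maximal cyclic overgroup the {\em period} of $\sigma$. By the same fact, every subsegment of $\sigma$ of length $2\ell(\kappa)$ is primitive. In particular, every segment contains a primitive segment with the same midpoint.

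\begin{lem}\label{sparse}
The boxes of a primitive segment $\sigma$ are sparse.
\end{lem}

\begin{proof}
Let $B=I\times J$ be a box of $\sigma$, and suppose that $\gamma_1B,\dots,\gamma_4B$ contain $(x,y)$. Each $\gamma_iB$ has one gap on the left of this geodesic and one on the right. Leaves do not cross, so two gaps on the same side are nested or have disjoint interiors. Suppose that gaps of $\gamma_iB$ and $\gamma_jB$ on the same side have disjoint interiors, the second being closer to $x$. Then the second lies in $\gamma_iI$ and the first lies in $\gamma_jJ$, as required.

Otherwise, the left gaps are nested and the right gaps are nested. The eight leaves are then linearly ordered by separation, with the left ones preceding the right ones. So the segments $\gamma_i\sigma$ lie in one arc, are coherently oriented, and have a common point. Two of them, say $\gamma_i\sigma$ and $\gamma_j\sigma$, differ by a shift of at most $|\sigma|/3$. Then $\gamma_j^{-1}\gamma_i$ has translation length at most $|\sigma|/3$, and its axis contains $\sigma$. This contradicts primitivity.
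\end{proof}

A {\em chain} is a sequence $\sigma_0,\dots,\sigma_n$ of primitive segments so that each $\sigma_{i+1}$ contains two translates of $\sigma_i$ with disjoint interiors.

\begin{prop}\label{chain}
There is $c=c(d,g)>0$, and for each $\Lambda\ge1$ there is $C_\Lambda=C(d,g,\Lambda)$, with the following property. If $\sigma_0,\dots,\sigma_n$ is a chain, $M_\rho(\sigma_n)\le\Lambda$ and $M_\eta(\sigma_0)\ge1/\Lambda$, then
$$d_k(\rho,\eta)\ge cn-C_\Lambda.$$
\end{prop}

\begin{proof}
For every Hitchin representation, $M(\sigma_{i+1})\ge2M(\sigma_i)$. So $M_\rho(\sigma_i)\le\eps_1$ and $M_\eta(\sigma_i)\ge2\eps_2$ for all but a number of indices $i$ bounded in terms of $d$, $g$ and $\Lambda$.

Take a path from $\rho$ to $\eta$. For each such $i$ there is a subpath along which $M(\sigma_i)$ goes from $\eps_1$ to $2\eps_2$ while staying in $[\eps_1,2\eps_2]$. Theorem \ref{D} applies to one of the two boxes of $\sigma_i$, so this subpath has length at least $\delta$. If $2^{i'-i}\eps_1>2\eps_2$, then the subpaths for $i$ and $i'$ occupy disjoint time intervals. Summing over a suitably spaced set of indices gives the result.
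\end{proof}

We will obtain chains from rectangles. Let $R$ be an open rectangle embedded in $S$, with horizontal and vertical sides and without singularities. The image in $\mathsf T$ of a lift of $R$ has as its closure a segment $\sigma(R)$, well defined up to translation. We say that a rectangle $R'$ {\em runs through} $R$ $n$ times if each of its horizontal leaves crosses $R$ from one vertical side to the other at least $n$ times.

\begin{lem}\label{rect}
If $R'$ runs through $R$ three times, then $\sigma(R')$ contains a primitive segment which contains two translates of $\sigma(R)$ with disjoint interiors.
\end{lem}

\begin{proof}
A leaf of $R'$ crosses $R$ twice in the same direction. So a lift of this leaf crosses lifts $\widetilde R$ and $\gamma\widetilde R$ coherently. Write $\widetilde R$ as the product of the interiors of $\sigma\subset\mathsf T$ and $\sigma'\subset\mathsf T'$. The hull $\zeta$ of $\sigma\cup\gamma\sigma$ lies in the axis of $\gamma$ and in a translate of $\sigma(R')$, and $|\zeta|=\ell(\gamma)+|\sigma|$. If $\zeta$ is primitive, we are done. Otherwise let $\kappa$ be its period, chosen to translate in the same direction as $\gamma$.

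We claim that $\ell(\kappa)\ge|\sigma|$. If not, then $\ell(\gamma)+\ell(\kappa)\le|\zeta|$, so $\gamma$ is a power of $\kappa$. The interiors of $\sigma'$ and $\gamma\sigma'$ meet, because $\widetilde R$ and $\gamma\widetilde R$ share a horizontal leaf. Hence the interior of $\sigma'$ contains a fundamental segment of the axis of $\kappa$ in $\mathsf T'$, and so it meets the interior of $\kappa\sigma'$. The interiors of $\sigma$ and $\kappa\sigma$ also meet. Since $\widetilde S\to\mathsf T\times\mathsf T'$ is injective, $\widetilde R$ meets $\kappa\widetilde R$. This is impossible, as $R$ is embedded.

The initial subsegment of $\zeta$ of length $2\ell(\kappa)$ is primitive. By the claim it contains $\sigma$ and $\kappa\sigma$, and these have disjoint interiors.
\end{proof}

\section{Translation lengths and undistortion}\label{translation}

Let $d_P$ be the metric on the pants graph, and let $\tl_P$ denote stable translation length for $d_P$. Brock \cite{Br1} showed that the pants graph is equivariantly quasi-isometric to $(\mathcal T(S),d_{WP})$.

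\begin{prop}\label{tl}
If $\phi$ is pseudo-Anosov, then $\tl_k(\phi)\ge c\cdot\tl_P(\phi)$.
\end{prop}

\begin{proof}
Suppose that $\phi$ contracts the vertical direction. Both sides are homogeneous, so we may pass to a power and assume that $\phi$ preserves a vertical separatrix. Call an initial segment of this separatrix {\em admissible} if its free endpoint is joined to a singularity by a horizontal segment which does not otherwise meet it. First return of the horizontal foliation to an admissible segment cuts $S$ into embedded rectangles, called {\em bands}. The number of bands is bounded in terms of $g$.

The admissible segments contained in a given one form a sequence $X_0\supset X_1\supset\cdots$, and consecutive terms differ by a Rauzy move \cite{Vee,BL}. We recall what this means. The bands over $X_n$ can be labelled $R_n(b)$, with $b$ in a fixed finite alphabet $\mathcal A$. Two different bands have an end at the free endpoint of $X_n$, one on each side. The one with the longer vertical sides is the {\em winner} $w$, and the other is the {\em loser} $l$. Then:
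\begin{itemize}
\item $R_{n+1}(l)$ runs through both $R_n(l)$ and $R_n(w)$;
\item if $b\ne l$, then $R_{n+1}(b)$ runs through $R_n(b)$;
\item $w$ is either the winner or the loser of the next move.
\end{itemize}
The segment $\phi(X_0)$ is admissible, so it equals $X_N$ for some $N\ge1$. Thus $\phi^n$ takes the bands over $X_0$ to the bands over $X_{nN}$.

A {\em run} is a maximal string of consecutive moves with the same winner. Let $Z_n$ be the number of runs which meet the first $nN$ moves.

\smallskip\noindent
{\em Step 1: $n\cdot\tl_P(\phi)\le C(Z_n+1)$.} Collapsing $X_j$ and taking the cores of the bands gives a one-vertex graph $\mathcal G_j\subset S$, with boundedly many edges, whose complementary regions are discs. Up to homeomorphism there are finitely many such graphs. So $\mathcal G_j$ determines a pants decomposition $P_j$ having bounded intersection with it, equivariantly and up to bounded distance.

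A move slides an end of the edge $l$ along the loop $w$, so it moves $P_j$ a bounded distance. During a run, all slides are along the same side of the same simple loop $w$. Once every edge end on that side has been slid, the graph has changed by a Dehn twist about $w$. So a run changes the graph by a power of this twist and at most $2|\mathcal A|$ slides. The twist fixes a pants decomposition containing $w$ at bounded distance from $P_j$. Hence each run moves $P_j$ a bounded distance, and $d_P(P_0,\phi^nP_0)\le C(Z_n+1)$.

\smallskip\noindent
{\em Step 2: There is $n_0=n_0(g)$ so that, during any $n_0$ consecutive runs, for some label $b$ the final band labelled $b$ runs through the initial band labelled $b$ four times.} The winner of each run loses to the winner of the next run. So any $|\mathcal A|+1$ consecutive runs contain a cycle $b_1,\dots,b_r,b_{r+1}=b_1$, with $b_1,\dots,b_r$ distinct and $r\ge2$, in which each $b_i$ loses to $b_{i+1}$. There are boundedly many such cycles. So if $n_0$ is large, the same cycle occurs in $2|\mathcal A|$ disjoint blocks of runs.

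From $r$ successive occurrences, select the moves in which $b_r$ loses to $b_1$, then $b_{r-1}$ loses to $b_r$, and so on, ending with $b_1$ losing to $b_2$. After the first of these, the band $b_r$ runs through the initial band $b_1$. After the second, so does the band $b_{r-1}$. After the last, the band $b_1$ runs through the initial band $b_1$ twice. Repeating this with $r$ further occurrences proves the claim.

\smallskip\noindent
{\em Step 3.} Divide the runs into consecutive groups of $n_0$. One label $b$ satisfies the conclusion of Step 2 for a proportion at least $1/|\mathcal A|$ of the groups. Applying Lemma \ref{rect} to each of these groups gives a chain $\sigma_0,\dots,\sigma_j$ with $j\ge cZ_n-C$. Here $\sigma_0$ contains a translate of $\sigma(R_0(b))$, and $\sigma_j$ lies in a translate of $\sigma(R_{nN}(b))$. The latter segment is $\phi^n\sigma(R_0(b'))$ for some $b'\in\mathcal A$.

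Fix $\rho\in\Hit$, and choose $\Lambda$ so that $1/\Lambda\le M_\rho(\sigma(R_0(a)))\le\Lambda$ for all $a\in\mathcal A$. Then $M_\rho(\sigma_0)\ge1/\Lambda$ and $M_{\phi^n\rho}(\sigma_j)\le\Lambda$. Proposition \ref{chain} and Step 1 give
$$d_k(\rho,\phi^n\rho)\ge cn\cdot\tl_P(\phi)-C',$$
where $C'$ depends on $\Lambda$ but not on $n$. Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
On $\mathcal T(S)$ we have $d_k\le Cd_{WP}$. So, by Proposition \ref{tl}, $\tl_k(\phi)$ is comparable to the Weil--Petersson translation length of $\phi$. By \cite{Br2}, this is comparable to $\mathrm{vol}(N_\phi)$.
\end{proof}

To pass from translation lengths to distances we use a closing lemma. It is a standard kind of consequence of the work of Masur and Minsky \cite{MM1,MM2}, and we include the argument.

\begin{lem}\label{closing}
Fix a pants decomposition $P$. There are a finite set $\mathcal F\subset\Mod$ and constants $c,C>0$ with the following property. For every $\phi\in\Mod$ there is $h\in\mathcal F$ so that $\phi h$ is pseudo-Anosov and $\tl_P(\phi h)\ge c\,d_P(P,\phi P)-C$.
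\end{lem}

\begin{proof}
The curve graph is hyperbolic. Write $d_S$ for its metric, and $(\cdot|\cdot)$ for the Gromov product based at a component $a$ of $P$. Let $h_1,h_2,h_3$ be high powers of three independent pseudo-Anosov classes. There is $C_0$, independent of the powers, so that for any vertex $z$ at most one $i$ has $(z|h_ia)>C_0$, and at most one $i$ has $(z|h_i^{-1}a)>C_0$. Choose the powers so that $d_S(a,h_ia)\ge L$, where $L$ is much larger than $C_0$ and the hyperbolicity constant. Let $\mathcal F=\{h_ih_j\}$.

Choose $i$ with $(\phi^{-1}a|h_ia)\le C_0$, and set $\phi_1=\phi h_i$. Then $d_S(a,\phi_1a)\ge L-2C_0$. Choose $j$ with $(\phi_1^{-1}a|h_ja)\le C_0$ and $(\phi_1a|h_j^{-1}a)\le C_0$, and set $\psi=\phi_1h_j$. The broken geodesic through
$$\dots,\ h_j^{-1}a,\ a,\ \phi_1a,\ \psi a,\ \psi\phi_1a,\ \psi^2a,\ \dots$$
has long sides and bounded Gromov products at its corners. So it is a uniform quasi-geodesic, $\psi$ is pseudo-Anosov, and $d_S(a,\psi^na)\ge n\,d_S(a,\phi_1a)$.

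Let $Y$ be a proper non-annular subsurface for which the projection distance $d_Y(P,\phi_1P)$ is large. By the bounded geodesic image theorem, $\partial Y$ is within distance $1$ of $[a,\phi_1a]$. For $n\ge1$, the geodesics $[\psi a,\psi^na]$ and $[\psi^{-n}a,h_j^{-1}a]$ are far from this segment, so they have bounded projections to $Y$. The distances $d_Y(\phi_1P,\psi P)$ and $d_Y(h_j^{-1}P,P)$ are bounded as well, because all projection distances between $P$ and $h_j^{\pm1}P$ are bounded. Hence
$$d_{\psi^lY}(P,\psi^nP)\ge d_Y(P,\phi_1P)-C\qquad\text{for }0\le l<n.$$
As $Y$ and $l$ vary, the subsurfaces $\psi^lY$ are distinct, since the segments $\psi^l[a,\phi_1a]$ are far apart. The distance formula for the pants graph \cite{MM2} now gives $\tl_P(\psi)\ge c\,d_P(P,\phi_1P)-C$. Finally, $\phi P$ and $\phi_1P$ are a bounded distance apart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
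The upper bound holds because $\mathbf P^k$ restricts to a multiple of the Weil--Petersson metric. Fix $X\in\mathcal T(S)$. Moduli space has finite Weil--Petersson diameter, so it suffices to prove the lower bound for $X$ and $\phi X$, where $\phi\in\Mod$. With $h$ as in Lemma \ref{closing}, Proposition \ref{tl} gives
$$d_k(X,\phi X)\ge d_k(X,\phi hX)-C\ge\tl_k(\phi h)-C\ge c\,d_P(P,\phi P)-C.$$
The result follows from \cite{Br1}.
\end{proof}

\section{Representations far from the Fuchsian locus}

The Liouville current of a hyperbolic surface cannot give large mass to both of two crossing boxes. We show that, when $d\ge3$, the current of a Hitchin representation can, however thin the boxes are. Write $\bar\mu^\eta=\mu_k^\eta+\mu_{d-k}^\eta$.

\begin{lem}\label{bend}
Let $b$ and $c$ be oriented simple closed curves which intersect, always with the same sign. Let $B$ and $B'$ be boxes whose interiors contain an axis of $b$ and an axis of $c$, respectively. Then there is $\eta\in\Hit$ with $\bar\mu^\eta(B)\ge1$ and $\bar\mu^\eta(B')\ge1$.
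\end{lem}

\begin{proof}
Write $B=I\times J$, and regard $b$ as an element of $\Gamma$ with $(b^+,b^-)$ in the interior of $B$. Choose $x\in I\setminus\{b^+\}$, and choose $l\ge1$ with $b^{-l}x\in J$. Lemma \ref{collar}, applied to the points $b^+,x,b^{-l}x,b^-$, and (\ref{scale}) give
$$\mu_k^\eta(B)\ge-\tfrac12\log\big(1-e^{-l\alpha_k(\eta(b))}\big)$$
for every $\eta$. So $\bar\mu^\eta(B)\ge1$ as soon as $\alpha_k(\eta(b))$ is small enough.

Since $d\ge3$, there is a non-zero traceless diagonal matrix $H$, with non-increasing entries, such that $\alpha_k(H)=0$. For a Fuchsian representation $X$, let $\eta_s$ be obtained by bending $X$ along $c$ by $e^{sH}$, written in an eigenbasis of $X(c)$. This is a continuous deformation of $X$, so $\eta_s$ is Hitchin. All $r$ crossings of $b$ with $c$ have the same sign. So, for a suitable choice of the direction of bending,
$$\eta_s(b)=\big(A_1e^{sH}A_1^{-1}\big)\cdots\big(A_re^{sH}A_r^{-1}\big)\,X(b).$$
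Here $c_1,\dots,c_r$ are consecutive lifts of $c$ crossing the axis of $b$, and $A_j$ is the image in $\mathsf{SL}(d,\mathbb R)$ of a hyperbolic isometry taking the oriented line $c_1$ to $c_j$.

Let the length $\ell$ of $b$ on $X$ tend to $0$. Normalize the upper half-plane so that $b$ acts by $z\mapsto e^\ell z$ and $c_1$ passes through $i$. The lines $c_j$ lie between $c_1$ and $bc_1$. So their endpoints are obtained from those of $c_1$ by multiplying by factors in $[1,e^\ell]$. After conjugating by a rotation about $i$ which puts $c_1$ in a fixed position, we may therefore assume that $X(b)$ and all the $A_j$ tend to the identity.

For each $n$, the matrices $e^{-s\omega_n(H)}\Lambda^ne^{sH}$ with $s\ge0$ are positive diagonal matrices of norm $1$. Their closure is compact, and the $r$-th power of each matrix in it has spectral radius $1$. By continuity of the spectral radius,
$$\omega_n(\eta_s(b))-rs\,\omega_n(H)\to0\qquad\text{as }\ell\to0,$$
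uniformly in $s\ge0$. Since $\alpha_k=2\omega_k-\omega_{k-1}-\omega_{k+1}$ vanishes on $H$, we get $\alpha_k(\eta_s(b))\to0$ uniformly in $s$. Fix $X$ with $\ell$ so small that these differences are bounded and $\bar\mu^{\eta_s}(B)\ge1$ for all $s\ge0$.

Now let $s\to\infty$. Since $\omega_k(H)>0$, Theorem \ref{facts}(3) shows that $i(\bar\mu^{\eta_s},b)\to\infty$. On the other hand, $i(\bar\mu^{\eta_s},\gamma)$ is constant if $\gamma$ is $c$ or is disjoint from $c$. The space of projective currents is compact \cite{Bon}. So a subsequence of the $\bar\mu^{\eta_s}$, divided by constants tending to infinity, converges to a non-zero flip-invariant current having zero intersection with all such $\gamma$. These curves fill the components of $S\setminus c$, so the limit is a positive multiple of $c$. Hence $\bar\mu^{\eta_s}(B')\to\infty$ along the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
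Take a square-tiled translation surface of genus $g$ and an affine pseudo-Anosov map $\phi$ of it \cite{Thu}. After passing to a power and lifting, we may assume that $\phi$ fixes a regular point $z\in\widetilde S$. Let $l^+$ and $l^-$ be the leaves through $z$ of the attracting and repelling foliations, and let $\mathsf T^\pm$ be the trees of leaves of these foliations. The map $\phi^{\pm1}$ contracts $\mathsf T^\pm$ about $l^\pm$.

Choose primitive segments $\sigma^\pm\subset\mathsf T^\pm$, with midpoint $l^\pm$, which are images of segments of $l^\mp$. Take them so short that the two intervals of a box of $\sigma^-$ lie in different gaps of a box of $\sigma^+$. The projection of $l^\pm$ to $S$ is dense. So the interior of $\sigma^\pm$ contains a translate, away from $l^\pm$, of a small subsegment centered at $l^\pm$. After passing to a further power of $\phi$, the sequences
$$\phi^{n}\sigma^+,\dots,\phi\sigma^+,\sigma^+\qquad\text{and}\qquad\phi^{-n}\sigma^-,\dots,\phi^{-1}\sigma^-,\sigma^-$$
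are therefore chains for every $n$.

Fix $n$, and let $a$ be the core curve of a cylinder. For large $j$, the curve $b=\phi^j(a)$ has an axis in the interior of a box of $\phi^n\sigma^+$. Likewise $c=\phi^{-j}(a)$ has an axis in the interior of a box of $\phi^{-n}\sigma^-$. These axes cross. The curves $b$ and $c$ are closed straight lines on a translation surface, so all their intersections have the same sign. Lemma \ref{bend} gives $\eta\in\Hit$ with
$$M_\eta(\phi^n\sigma^+)\ge1\qquad\text{and}\qquad M_\eta(\phi^{-n}\sigma^-)\ge1.$$

Let $X$ be any Fuchsian representation. Then $\mu_k^X=k(d-k)\mathcal L$, where $\mathcal L$ is the Liouville current of $X$. If $B^\perp$ is the product of the two gaps of a box $B$, then $e^{-\mathcal L(B)}+e^{-\mathcal L(B^\perp)}=1$ (see \cite{Bon}). So one of $M_X(\sigma^+)$ and $M_X(\sigma^-)$ is at most $\Lambda=2k(d-k)\log2$. Proposition \ref{chain}, applied to the corresponding chain, shows that
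$$d_k(X,\eta)\ge cn-C_\Lambda.$$
The constants do not depend on $X$ or $n$. So $d_k(\eta,\mathcal T(S))\ge cn-C_\Lambda$, and $n$ was arbitrary. The Fuchsian locus is $\Mod$-invariant, so $\Hit/\Mod$ has infinite diameter.
\end{proof}

\end{document}
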